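\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\cO}{\mathcal{O}}
\newcommand{\PP}{\mathbb{P}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Ker}{Ker}

\begin{document}

\title{Bogomolov's Inequality and the Frobenius Pullbacks of the Cotangent Bundle}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}

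Let $X$ be a smooth projective surface over an algebraically closed field $k$, let $H$ be an ample divisor on $X$, and let $E$ be a torsion free sheaf of rank $r$, with discriminant $\Delta(E)=2rc_2(E)-(r-1)c_1(E)^2$. If $k$ has characteristic zero and $E$ is slope semistable, then $\Delta(E)\geq 0$ by Bogomolov's theorem \cite{Bog}. In characteristic $p>0$ this is false, for instance on Raynaud's counterexamples to Kodaira vanishing \cite{Ray}. This paper concerns two questions: on which surfaces does the inequality survive, and by how much can it fail on the others?

In rank two, the work of Shepherd-Barron \cite{SB} traces any failure to a big line bundle inside $\Omega_X$. In higher rank the known results are of a different kind. Langer proved the inequality for strongly semistable sheaves, and for semistable sheaves with a correction term of order $r^4$ \cite{La1}. He also proved it for Higgs sheaves of rank at most $p$ when $X$ lifts modulo $p^2$ \cite{La3}, and for sheaves of every rank when $X$ is neither of general type nor quasi-elliptic of Kodaira dimension one \cite{La4}. H.~Sun \cite{Sun} treated surfaces with a finite separable cover by a product of curves. Koseki \cite{Kos2} showed that there is always a bound $\Delta(E)\geq -C_Xr^2$, with $C_X=5K_X^2-\chi(\cO_X)+2$ for a minimal surface of general type, and he raised the problem of finding the best form of the inequality.

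Whether a correction term is needed at all has been open even for smooth surfaces in $\PP^3$ (see \cite[Section 6]{Kos1}). For hypersurfaces, Koseki \cite{Kos1,Kos2} proved the weaker inequality in which $c_1(E)$ is replaced by its projection to the line spanned by the hyperplane class. This settles the case of Picard number one.

We shall bound the failure by a single invariant of $\Omega_X$. Let $F$ be the absolute Frobenius morphism of $X$. For a vector bundle $V$ on $X$, set
$$h_F(V)=\limsup_{e\to\infty}\frac{h^0(X;F^{e*}V)}{p^{2e}}.$$
(Such limits are also studied in \cite{Zh}.) This number is finite, and it is zero unless some $F^{e*}V$ contains an ample line bundle as a subsheaf.

\begin{theorem}\label{main}
Let $X$ be a smooth projective surface in characteristic $p>0$, and let $E$ be a torsion free sheaf of rank $r$ which is slope semistable for some ample divisor. Then
$$\Delta(E)\geq -\frac{r^2}{6}\,h_F(\Omega_X).$$
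\end{theorem}

The correction term vanishes for many surfaces of general type, even some with ample cotangent bundle. In particular, we obtain the classical inequality for complete intersections, with no condition on the rank, the characteristic or the Picard group:

\begin{corollary}\label{ci}
Let $Z$ be a smooth projective variety in characteristic $p>0$, and let $Y\subseteq Z$ be a smooth connected complete intersection of nef divisors, of dimension $n\geq2$. Suppose that $T_Z$ is generated by global sections at the generic point of $Y$. Then
$$\Delta(E)\cdot H^{n-2}\geq0$$
for every ample divisor $H$ on $Y$ and every torsion free sheaf $E$ on $Y$ which is slope semistable for $H$. This applies to all smooth complete intersections in projective space, and to those cut out by ample divisors in a flag variety or an abelian variety.
\end{corollary}

For Higgs sheaves, the same invariant gives a complete answer to the first question:

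\begin{theorem}\label{higgs}
For a smooth projective surface $X$ in characteristic $p>0$, with an ample divisor $H$, the following are equivalent:
\begin{enumerate}
\item[\rm(i)] Every slope semistable Higgs sheaf $(E,\theta)$ on $X$ satisfies $\Delta(E)\geq0$.
\item[\rm(ii)] The numbers $\Delta(E)/(\rk E)^2$, for $(E,\theta)$ a slope semistable Higgs sheaf on $X$, are bounded below.
\item[\rm(iii)] No Frobenius pullback $F^{e*}\Omega_X$ contains an ample line bundle.
\item[\rm(iv)] $h_F(\Omega_X)=0$.
\end{enumerate}
These conditions hold for the surfaces in Corollary~\ref{ci}.
\end{theorem}

We do not claim that (iv) is necessary if one considers only sheaves without a Higgs field. However, the coefficient $1/6$ in Theorem~\ref{main} cannot be lowered in any characteristic:

\begin{theorem}\label{sharp}
Let $X\to B$ be a smooth non-isotrivial family of curves of genus at least two over a smooth projective curve. Then $h_F(\Omega_X)=K_{X/B}^2/2>0$. The infimum of $\Delta(E)/(\rk E)^2$, over all torsion free sheaves which are slope stable for some ample divisor, is $-h_F(\Omega_X)/6$.
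\end{theorem}

Here is an outline of the proof of Theorem~\ref{main}. We consider Higgs sheaves with coefficients in an arbitrary vector bundle $V$, and let $\beta(V)$ be the worst value of $-\Delta/r^2$ among the graded semistable ones with a fixed exponent of nilpotence. A Frobenius pullback, followed by passage to the graded object of a Simpson filtration \cite{Sim,La2,LSZ}, multiplies $\Delta$ by $p^2$ and replaces $V$ by $F^*V\oplus\Omega_X$. So it suffices to bound $\beta(V)$ by the number of sections of a fixed twist of $V$.

The main observation is that $\beta(V)$ does not change when $V$ is replaced by an extension of $V$ by copies of $\cO_X(-cH)$. We use this freedom to pass to a universal extension which kills an $H^1$, in the manner of Horrocks \cite{Hor}. Sections of the new bundle on a curve then come from sections of a twist of $V$ on $X$. Finally, the change in $\beta$ under a twist by $-H$ is controlled by sections on a curve. This last step uses a filtration of minimal norm, as in the work of Kempf \cite{Kempf} and of Haiden, Katzarkov, Kontsevich and Pandit \cite{HKKP}. Applying a discriminant inequality to an auxiliary extension is a device of Mumford \cite{Mum}; it is used with universal extensions in \cite{dJF}.

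The paper is arranged as follows. Section 1 defines $\beta(V)$ and recalls two results that we need. Section 2 describes the effect of extensions and twists of $V$, and Section 3 estimates the error made by a twist. In Section 4 we prove Theorem~\ref{main}, as a special case of an inequality for Higgs sheaves with arbitrary coefficients. Section 5 contains the examples and the proofs of the other three statements above.

\medskip
\noindent\textbf{Conventions:} From now on $k$ has characteristic $p>0$, and $X$ is a smooth projective surface over $k$. Replacing $H$ by a multiple, we assume that it is very ample, and we write $g$ for the genus of a smooth curve in $|H|$. Degrees and slopes on $X$ are taken with respect to $H$, and semistable means slope semistable. We fix a power $q$ of $p$ with $q\geq p$. For Theorem~\ref{main} one can take $q=p$ throughout.

\section{Discriminants of Higgs sheaves}

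For a torsion free sheaf $W$ of rank $r>0$, put
$$\nu(W)=\frac{c_1(W)}{r},\qquad \mu(W)=\nu(W)\cdot H,\qquad
\delta(W)=\frac{\Delta(W)}{r^2}=\nu(W)^2-\frac{2\ch_2(W)}{r}.$$
The number $\delta(W)$ is unchanged by tensoring with a line bundle. If $W$ has a filtration with torsion free quotients $W_i$ of ranks $t_ir$, then the additivity of the Chern character gives
\begin{equation}\label{add}
\delta(W)=\sum_it_i\delta(W_i)-\sum_it_i\bigl(\nu(W_i)-\nu(W)\bigr)^2.
\end{equation}

Let $V$ be a vector bundle on $X$, possibly zero. A \emph{$V$-Higgs sheaf} is a torsion free coherent sheaf $W$ with the structure of a module over $\Sym V^\vee$. Ordinary Higgs sheaves correspond to $V=\Omega_X$. Submodules will be called \emph{invariant} subsheaves, and semistability and Harder--Narasimhan filtrations are defined by means of them.

If the $W_i$ are the Harder--Narasimhan factors of a $V$-Higgs sheaf $W$, set
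$$\Var(W)=\sum_it_i\bigl(\mu(W_i)-\mu(W)\bigr)^2.$$
By (\ref{add}) and the Hodge index theorem,
\begin{equation}\label{hodge}
\delta(W)\geq\sum_it_i\delta(W_i)-\frac{\Var(W)}{H^2}.
\end{equation}

\begin{definition}
Let $\Lambda(V)$ be the quotient of $\Sym V^\vee$ by the ideal generated by the $q^{\text{th}}$ powers of local sections of $V^\vee$. A \emph{$V$-system} is a graded $\Lambda(V)$-module $W=\bigoplus_{j\in\mathbb Z}W_j$ which is nonzero, coherent and torsion free over $\cO_X$. Thus $V^\vee\cdot W_j\subseteq W_{j+1}$. We call $W$ semistable if it is semistable as a $V$-Higgs sheaf, and we set
$$\beta(V)=\sup\{-\delta(W): W\text{ is a semistable $V$-system}\}\in[0,\infty].$$
\end{definition}

Since $q$ is a power of $p$, the algebra $\Lambda(V)$ is locally $\cO_X[v_1,\dots,v_n]/(v_1^q,\dots,v_n^q)$, where the $v_i$ form a basis of $V^\vee$.

For $\lambda\in k^*$, the automorphism of a system $W$ which is multiplication by $\lambda^j$ on $W_j$ permutes the invariant subsheaves. It therefore preserves the Harder--Narasimhan filtration. Hence this filtration is graded, its factors are semistable systems, and (\ref{hodge}) gives
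\begin{equation}\label{basic}
-\delta(W)\leq\beta(V)+\frac{\Var(W)}{H^2}.
\end{equation}
We shall use this in the following form.

\begin{lemma}\label{compare}
Let $U$ be a $V$-system of rank $r$ and slope $\mu$, with a finite filtration by $\cO_X$-submodules. For a subsheaf $S\subseteq U$, let $r_j(S)$ be the rank of the $j^{\text{th}}$ quotient of the induced filtration on $S$. Suppose that there are real numbers $m_j$ such that
$$\deg S\leq\sum_jm_jr_j(S)$$
for every graded invariant subsheaf $S$, with equality for $S=U$. Then
$$-\delta(U)\leq\beta(V)+\frac1{H^2}\sum_j\frac{r_j(U)}{r}(m_j-\mu)^2.$$
\end{lemma}

\begin{proof}
Let $0=S_0\subset\dots\subset S_n=U$ be the Harder--Narasimhan filtration. Put
$$a_i=\mu(S_i/S_{i-1})-\mu,\qquad b_j=m_j-\mu,\qquad r_{ij}=r_j(S_i)-r_j(S_{i-1})\geq0.$$
By hypothesis, $\sum_{i\leq l}\sum_jr_{ij}(a_i-b_j)\leq0$ for all $l$, with equality for $l=n$. As the $a_i$ decrease, summation by parts gives $\sum r_{ij}a_i^2\leq\sum r_{ij}a_ib_j$. By the Cauchy--Schwarz inequality,
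$$r\Var(U)=\sum_{i,j} r_{ij}a_i^2\leq\sum_{i,j} r_{ij}b_j^2=\sum_jr_j(U)b_j^2.$$
Now apply (\ref{basic}).
\end{proof}

The proof of Theorem~\ref{main} uses two known theorems. The first is Koseki's bound \cite[Theorem 1.1]{Kos2}: there is a constant $C_X$ such that $\delta(E)\geq -C_X$ for all semistable torsion free sheaves $E$. In our notation,
\begin{equation}\label{finite}
\beta(0)<\infty.
\end{equation}
The value of the constant will play no role.

The second is Langer's version for Lie algebroids \cite[Theorem 5.5]{La2} of a theorem of Simpson \cite{Sim}; see also \cite{LSZ}.

\begin{theorem}[Langer]\label{simpson}
Let $L$ be a Lie algebroid on $X$ which is locally free of finite rank. Let $N$ be a torsion free coherent sheaf with an integrable $L$-connection, semistable with respect to $L$-invariant subsheaves. Then $N$ has a finite decreasing filtration by subsheaves $N^i$, with $L\cdot N^i\subseteq N^{i-1}$, such that $\bigoplus_iN^i/N^{i+1}$ is a semistable $L^\vee$-Higgs sheaf.
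\end{theorem}

We take the $N^i$ to be saturated, as we may without changing them in codimension one, and we place $N^i/N^{i+1}$ in degree $-i$.

\section{Changing the coefficient bundle}

\subsection{Extensions}

\begin{proposition}\label{ext}
Let $c\geq0$ and $m\geq 0$ be integers, and let
$$0\to\cO_X(-cH)^{m}\to G\to V\to0$$
be an exact sequence of vector bundles. Then $\beta(G)=\beta(V)$.
\end{proposition}

\begin{proof}
Dually, $V^\vee$ is a subbundle of $G^\vee$ with quotient $\cO_X(cH)^m$.

Let $W$ be a semistable $G$-system. Regard it as a $V$-system, and let $S$ be the first step of its Harder--Narasimhan filtration as such. The action of $G^\vee$ induces a map $S(cH)^m\to W/S$, which is a morphism of $V$-Higgs sheaves because $\Sym G^\vee$ is commutative. The source is semistable of slope at least $\mu(S)$, while all Harder--Narasimhan slopes of $W/S$ are smaller than $\mu(S)$. So the map is zero. Thus $S$ is invariant under $G^\vee$, and therefore $S=W$. This proves $\beta(G)\leq\beta(V)$.

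Conversely, let $W$ be a semistable $V$-system, and consider the induced module
$$U=\Lambda(G)\otimes_{\Lambda(V)}W.$$
Locally, $\Lambda(G)=\Lambda(V)[y_1,\dots,y_m]/(y_1^q,\dots,y_m^q)$. This is free over $\Lambda(V)$, so $U$ is torsion free and is a $G$-system.

Let $U_{\leq j}$ be the subsheaf generated by the elements $x\otimes w$, where $x$ is a product of at most $j$ sections of $G^\vee$. It is a $\Lambda(V)$-submodule. The local description shows that, as $V$-Higgs sheaves,
$$U_{\leq j}/U_{\leq j-1}\cong\Lambda\bigl(\cO_X(-cH)^m\bigr)_j\otimes W\cong W(jcH)^{n_j},$$
where $n_j$ is the number of monomials of degree $j$ in $y_1,\dots,y_m$ with all exponents less than $q$. Let $\sigma^2$ be the variance of $j$ for the probability weights $n_j/q^m$. Then (\ref{add}) gives
$$\delta(U)=\delta(W)-c^2\sigma^2H^2.$$

The quotients above are semistable $V$-Higgs sheaves of slopes $m_j=\mu(W)+jcH^2$. A subsheaf of $U$ invariant under $G^\vee$ is invariant under $V^\vee$, so it induces an invariant subsheaf of each quotient. Thus Lemma~\ref{compare} applies to the $G$-system $U$ with these $m_j$, and
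$$-\delta(U)\leq\beta(G)+c^2\sigma^2H^2.$$
The two terms involving $\sigma^2$ cancel, leaving $-\delta(W)\leq\beta(G)$.
\end{proof}

\subsection{Twists}

For a system $W=\bigoplus_j W_j$, define its \emph{weighted degree} by
$$D(W)=\sum_jj\bigl(\deg W_j-\mu(W)\rk W_j\bigr).$$

\begin{lemma}\label{twist}
If $W$ is a semistable $G$-system of rank $r$, then
$$-\delta(W)\leq\beta(G(-H))-\frac{2D(W)}{r}.$$
\end{lemma}

\begin{proof}
The sheaf $W'=\bigoplus_jW_j(jH)$ is a $G(-H)$-system. Its graded invariant subsheaves are the sheaves $S'=\bigoplus_j S_j(jH)$, where $\bigoplus_j S_j$ is a graded invariant subsheaf of $W$. Since $W$ is semistable,
$$\deg S'\leq\sum_j\bigl(\mu(W)+jH^2\bigr)\rk S_j,$$
with equality for $S'=W'$. Let $\sigma^2$ now be the variance of $j$ for the weights $(\rk W_j)/r$. Lemma~\ref{compare} gives $-\delta(W')\leq\beta(G(-H))+\sigma^2H^2$. On the other hand, applying (\ref{add}) to both $W$ and $W'$, we find
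$$\delta(W')=\delta(W)-\frac{2D(W)}r-\sigma^2H^2.$$
The lemma follows.
\end{proof}

\begin{lemma}\label{negative}
If $V^\vee$ is globally generated, then $\beta(V)\leq\beta(0)$.
\end{lemma}

\begin{proof}
Let $W$ be a semistable $V$-system. Global sections of $V^\vee$ act as endomorphisms of the sheaf $W$, so they preserve its maximal destabilizing subsheaf. That subsheaf is therefore invariant. Hence $W$ is semistable as a sheaf.
\end{proof}

\section{A bound for the weighted degree}

Let $K=k(X)$. The generic member of a general pencil in $|H|$ is a smooth, geometrically connected projective curve $C\subset X_\kappa$ of genus $g$ over $\kappa=k(\PP^1)$. Its function field is $K$, and a base point of the pencil gives a $\kappa$-rational point $x\in C$. If a torsion free sheaf on $X$ is locally free at the base points, then its pullback to $C$ is a vector bundle with the same generic fiber and the same degree.

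The aim of this section is to prove:

\begin{proposition}\label{weighted}
Let $W$ be a semistable $G$-system of rank $r$. If $C$ is the generic member of a sufficiently general pencil in $|H|$, then
$$-D(W)\leq\frac{r(q^2-1)}{12}\,h^0\bigl(C;G(3gH)|_C\bigr).$$
\end{proposition}

The right hand side arises from the following standard estimate.

\begin{lemma}\label{basis}
There are integers $n_i$ and sections $v_i\in H^0(C;G^\vee|_C(n_ix))$ which form a basis of the generic fiber $G^\vee_K$, and such that
$$\sum_i\max(n_i,0)\leq h^0\bigl(C;G(3gH)|_C\bigr).$$
\end{lemma}

\begin{proof}
Let $\mu_i$ be the Harder--Narasimhan slopes of $G|_C$, each repeated according to the rank of its factor, and put $n_i=\lfloor\mu_i\rfloor+2g$. Let $N$ be the step of the Harder--Narasimhan filtration of $G^\vee|_C$ whose minimal slope is $-\mu_i$. Then $N((n_i-1)x)$ has minimal slope greater than $2g-2$, so its $H^1$ vanishes. Hence $N(n_ix)$ is generated by global sections at $x$, and so also at the generic point. We obtain the $v_i$ by extending a basis from each step of the filtration to the next.

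Let $G_+\subseteq G|_C$ be the step whose slopes are the $\mu_i>-2g$. By Riemann--Roch,
$$h^0\bigl(C;G_+(3gH)\bigr)\geq\sum_{\mu_i>-2g}(\mu_i+3gH^2+1-g)\geq\sum_{\mu_i>-2g}(\mu_i+2g)\geq\sum_i\max(n_i,0).\qedhere$$
\end{proof}

In the rest of this section, a \emph{filtration} $\Phi$ of a finite dimensional $K$-vector space is a flag with strictly decreasing real weights attached to its successive steps. We write $\Phi^s$ for the largest step of weight at least $s$, and $\gr_s=\Phi^s/\Phi^{>s}$. The weight of a nonzero vector is the largest $s$ such that it lies in $\Phi^s$. Put
$$\wt(\Phi)=\sum_ss\dim\gr_s,\qquad\|\Phi\|^2=\sum_ss^2\dim\gr_s.$$
An endomorphism $v$ \emph{raises $\Phi$ by $a$} if $v\Phi^s\subseteq\Phi^{s+a}$ for all $s$. Here $a$ may be any real number.

A filtration can be multiplied by a nonnegative number, by scaling its weights. The sum of two filtrations is defined by
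$$(\Phi+\Psi)^s=\sum_{a+b=s}\Phi^a\cap\Psi^b.$$
Any two flags have a common adapted basis, and in such a basis the weights add. Thus $\wt(\Phi+\Psi)=\wt(\Phi)+\wt(\Psi)$. It is clear from the formula that, if $v$ raises $\Phi$ by $a$ and $\Psi$ by $b$, then it raises $\Phi+\Psi$ by $a+b$. Also, if $\Phi$ and $\Psi$ are compatible with a grading, then so is their sum, and it can be computed on each graded piece. Sums of several filtrations are formed from left to right.

\begin{proof}[Proof of Proposition~\ref{weighted}]
Write $\mu=\mu(W)$ and $\deg'S=\deg S-\mu\rk S$.

\smallskip
\noindent\emph{Step 1: a filtration of minimal norm.}
Call a filtration of the generic fiber $W_K$ \emph{admissible} if its steps are graded subspaces and every element of $G_K^\vee$ raises it by $1$. The grading of $W$ itself defines an admissible filtration.

We claim that there is an admissible filtration of minimal norm. A graded filtration can be described by a complete flag of graded subspaces $0=M_0\subset\dots\subset M_r=W_K$ and weights $w_1\geq\dots\geq w_r$. Let $b(a)$ be the least $b$ with $G^\vee_K\cdot M_a\subseteq M_b$. Admissibility means that $w_{b(a)}\geq w_a+1$ whenever $b(a)\neq0$. There are only finitely many possible functions $b$. So the weight vectors of admissible filtrations form a finite union of closed polyhedra in $\mathbb R^r$, and the claim follows.

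Fix such a filtration $\Phi$, and set
$$U_{s,j}=(W_j\cap\Phi^s)/(W_j\cap\Phi^{>s}),\qquad U_s=\bigoplus_jU_{s,j},\qquad U=\bigoplus_sU_s.$$
These sheaves are torsion free. The sheaf $U$ is a $\Lambda(G)$-module of rank $r$, with $G^\vee\cdot U_{s,j}\subseteq U_{s+1,j+1}$.

For each real $t$, the subsheaf $\bigoplus_j(W_j\cap\Phi^{t+j})$ of $W$ is invariant, so it has $\deg'\leq0$. Since $\deg'W=0$, summation by parts gives $\sum_{s,j}(s-j)\deg'U_{s,j}\leq0$. In other words,
\begin{equation}\label{step1}
D(W)\geq\sum_ss\deg'U_s.
\end{equation}

\smallskip
\noindent\emph{Step 2: the first variation.}
For a filtration $\Psi$ of $U_K$ compatible with the bigrading, put
$$\langle\Psi\rangle=\sum_ss\cdot\wt\bigl(\Psi|(U_s)_K\bigr).$$
This is additive and positively homogeneous in $\Psi$. We claim that
\begin{equation}\label{step2}
\langle\Psi\rangle\geq0\quad\text{if the steps of $\Psi$ are preserved by $G_K^\vee$.}
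\end{equation}

To see this, refine $\Phi$ by means of $\Psi$. If $u\in W_K$ has $\Phi$-weight $s$ and its class in $(U_s)_K$ has $\Psi$-weight $t$, give $u$ the weight $s+\varepsilon t$. For small $\varepsilon>0$ this defines a graded filtration $\Phi_\varepsilon$.

Let $v\in G^\vee_K$ with $vu\neq0$, and let $(s',t')$ be the two weights of $vu$. Either $s'=s+1$, in which case $t'\geq t$ by the assumption on $\Psi$, or $s'>s+1$. Only finitely many weights occur. So, for all sufficiently small $\varepsilon$, we have $s'+\varepsilon t'\geq s+\varepsilon t+1$ in both cases, and $\Phi_\varepsilon$ is admissible. Since
$$\|\Phi_\varepsilon\|^2=\|\Phi\|^2+2\varepsilon\langle\Psi\rangle+\varepsilon^2\|\Psi\|^2,$$
the minimality of $\Phi$ implies (\ref{step2}).

\smallskip
\noindent\emph{Step 3: an invariant filtration of $U_K$.}
Choose the pencil so that $U$ is locally free at its base points, and let $v_i$ and $n_i$ be as in Lemma~\ref{basis}. Let $\Psi_0$ be the Harder--Narasimhan filtration of the vector bundle $U|_C$, a factor of slope $\lambda$ being given the weight $\lambda-\mu$. It is compatible with the bigrading, and
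$$\langle\Psi_0\rangle=\sum_ss\deg'U_s.$$
Since $v_i$ defines a map $U|_C\to U|_C(n_ix)$, it raises $\Psi_0$ by $-n_i$.

Next let $\Psi_i$ be the monodromy filtration of the nilpotent endomorphism $v_i$ of $U_K$:
$$\Psi_i^t=\sum_{\substack{a,b\geq0\\ a-b\geq2t}}\im v_i^a\cap\Ker v_i^{b+1}.$$
It is compatible with the bigrading, and it is preserved by all the $v_l$, because they commute with $v_i$. Choose a Jordan basis for $v_i$ consisting of bihomogeneous vectors. On a chain $u,v_iu,\dots,v_i^{\ell-1}u$ of this basis, the vector $v_i^au$ has $\Psi_i$-weight $a-(\ell-1)/2$. In particular, $v_i$ raises $\Psi_i$ by $1$. If $u\in(U_s)_K$, the contribution of the chain to $\langle\Psi_i\rangle$ is
$$\sum_{a=0}^{\ell-1}(s+a)\Bigl(a-\frac{\ell-1}2\Bigr)=\frac{\ell(\ell^2-1)}{12}.$$
Since $v_i^q=0$, every chain has $\ell\leq q$. Hence $\langle\Psi_i\rangle\leq r(q^2-1)/12$.

Now set $\Psi=\Psi_0+\sum_i\max(n_i,0)\Psi_i$. Each $v_i$ raises $\Psi$ by $-n_i+\max(n_i,0)\geq0$. As the $v_i$ span $G_K^\vee$, we can apply (\ref{step2}), and we obtain
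$$0\leq\langle\Psi\rangle\leq\sum_ss\deg'U_s+\frac{r(q^2-1)}{12}\sum_i\max(n_i,0).$$
Together with (\ref{step1}) and Lemma~\ref{basis}, this proves the proposition.
\end{proof}

\section{Proof of the inequality}

\subsection{A bound by global sections}

Put $M=K_X+(3g+3)H$. It is essential below that this divisor does not depend on $V$.

\begin{theorem}\label{sections}
For every vector bundle $V$ on $X$,
$$\beta(V)\leq\beta(0)+\frac{q^2-1}{6}\,h^0(X;V(M)).$$
\end{theorem}

\begin{proof}
Let $c=3g+2$, so that $M-H=K_X+cH$, and let $B=H^1(X;V(M-H))$. By Serre duality, $\Ext^1(V,B\otimes\cO_X(-cH))=B\otimes B^\vee$. The identity of $B$ defines the universal extension
$$0\to B\otimes\cO_X(-cH)\to G\to V\to0.$$
After twisting by $M-H$, the coboundary map $B\to B\otimes H^2(X;K_X)$ is an isomorphism. Hence the map
\begin{equation}\label{zero}
H^1(X;G(M-H))\to H^1(X;V(M-H))
\end{equation}
is zero.

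Let $C$ be as in Section 3, and put $d=h^0(X;V(M))-h^0(X;V(M-H))$. Compare the restriction sequences from $X_\kappa$ to $C$ for $G(M)$ and for $V(M)$. By the vanishing of (\ref{zero}), the image of
$$H^0(C;G(M)|_C)\to H^0(C;V(M)|_C)$$
is killed by the coboundary map to $H^1(X_\kappa;V(M-H))$. So this image lies in the image of $H^0(X_\kappa;V(M))$, which has dimension $d$.

The map $H^0(C;G(3gH)|_C)\to H^0(C;V(3gH)|_C)$ is injective, since $\cO_C(-2H)$ has no nonzero sections. Multiply by a nonzero section of $\cO_C(M-3gH)=\omega_C(2H)$. This gives an injection of $H^0(C;G(3gH)|_C)$ into $H^0(C;V(M)|_C)$ which factors through $H^0(C;G(M)|_C)$. Therefore
$$h^0\bigl(C;G(3gH)|_C\bigr)\leq d,$$
whichever pencil was chosen.

By Lemma~\ref{twist} and Proposition~\ref{weighted}, $\beta(G)\leq\beta(G(-H))+(q^2-1)d/6$. By Proposition~\ref{ext}, $\beta(G)=\beta(V)$ and $\beta(G(-H))=\beta(V(-H))$. Thus
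$$\beta(V)\leq\beta(V(-H))+\frac{q^2-1}6\Bigl(h^0(X;V(M))-h^0(X;V(M-H))\Bigr).$$
Apply this successively to $V,V(-H),V(-2H),\dots$. The sum of the error terms telescopes, and $\beta(V(-aH))\leq\beta(0)$ for $a\gg0$ by Lemma~\ref{negative}.
\end{proof}

\subsection{Frobenius pullback}

\begin{proposition}\label{frob}
For every vector bundle $V$, we have $p^2\beta(V)\leq\beta(F^*V\oplus\Omega_X)$.
\end{proposition}

\begin{proof}
Write $\nabla$ for the canonical connection on a Frobenius pullback. The bundle $L=T_X\oplus F^*V^\vee$ is a Lie algebroid, whose anchor is the first projection and whose bracket is
$$[(\xi,v),(\xi',v')]=([\xi,\xi'],\nabla_\xi v'-\nabla_{\xi'}v).$$
Let $W$ be a semistable $V$-system. The pulled back action $F^*V^\vee\otimes F^*W\to F^*W$ is horizontal. So letting $(\xi,v)$ act by $\nabla_\xi+v$ defines an integrable $L$-connection on the torsion free sheaf $F^*W$.

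By Cartier descent, an $L$-invariant subsheaf of $F^*W$ has the form $F^*S$ with $S\subseteq W$. Since $F$ is faithfully flat, $S$ is invariant under $V^\vee$. Hence $F^*W$ is semistable with respect to $L$-invariant subsheaves.

Let $N^i$ be a filtration of $F^*W$ as in Theorem~\ref{simpson}, and let $W'$ be the graded object. It is a semistable graded $L^\vee$-Higgs sheaf with $\delta(W')=p^2\delta(W)$. It remains to check that $q^{\text{th}}$ powers act by zero.

For sections of $F^*V^\vee$ this is already true on $F^*W$. For a vector field $\xi$, we have $\nabla_\xi^p=\nabla_{\xi^p}$, since the $p$-curvature vanishes. This operator maps $N^i$ into $N^{i-1}\subseteq N^{i-p+1}$, so the $p^{\text{th}}$ power of the action of $\xi$ on $W'$ is zero. As $q$ is a power of $p$ and $q\geq p$, it follows that $W'$ is an $L^\vee$-system.
\end{proof}

\begin{lemma}\label{hF}
Let $V$ be a vector bundle and $A$ a divisor on $X$.
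\begin{enumerate}
\item[\rm(i)] $h^0(X;(F^{e*}V)(A))=h^0(X;F^{e*}V)+O(p^e)$.
\item[\rm(ii)] The number $h_F(V)$ is finite. It is positive if and only if some $F^{e*}V$ contains an ample line bundle.
\end{enumerate}
\end{lemma}

\begin{proof}
Embed $V$ as a subbundle of $\cO_X(aH)^n$, so that $F^{e*}V$ is a subbundle of $\cO_X(p^eaH)^n$. This shows that $h_F(V)$ is finite. It also shows that, on a fixed smooth curve, a fixed twist of $F^{e*}V$ has $O(p^e)$ independent sections. Since $A$ is linearly equivalent to a difference of smooth curves, (i) follows.

If $h_F(V)>0$, then $(F^{e*}V)(-H)$ has a nonzero section for some $e$, by (i). Conversely, if $\cO_X(A)\subseteq F^{e*}V$ with $A$ ample, then $\cO_X(p^iA)\subseteq F^{(e+i)*}V$ for all $i$, and so $h_F(V)\geq A^2/(2p^{2e})$.
\end{proof}

\begin{theorem}\label{general}
Let $W$ be a semistable $V$-Higgs sheaf of rank $r$. Suppose either that $q\geq r$, or that $v^q$ acts as zero on $W$ for every local section $v$ of $V^\vee$. Then
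$$\Delta(W)\geq-\frac{r^2(q^2-1)}6\left(h_F(V)+\frac{h_F(\Omega_X)}{p^2-1}\right).$$
\end{theorem}

\begin{proof}
Apply Theorem~\ref{simpson} to $L=V^\vee$, with zero bracket and anchor. We obtain a semistable graded $V$-Higgs sheaf with the same Chern character as $W$. Sections of $V^\vee$ act nilpotently on it, so their $r^{\text{th}}$ powers vanish. Under either hypothesis it is therefore a $V$-system, and $-\delta(W)\leq\beta(V)$.

Iterating Proposition~\ref{frob} and then using Theorem~\ref{sections}, we get
\begin{align*}
p^{2e}\beta(V)&\leq\beta\Bigl(F^{e*}V\oplus\bigoplus_{i=0}^{e-1}F^{i*}\Omega_X\Bigr)\\
&\leq\beta(0)+\frac{q^2-1}6\Bigl(h^0\bigl(X;(F^{e*}V)(M)\bigr)+\sum_{i=0}^{e-1}h^0\bigl(X;(F^{i*}\Omega_X)(M)\bigr)\Bigr).
\end{align*}
Divide by $p^{2e}$ and let $e\to\infty$. The term $\beta(0)$ disappears by (\ref{finite}), and the twist by $M$ disappears by Lemma~\ref{hF}. Since $\sum_{l\geq1}p^{-2l}=1/(p^2-1)$, the result follows.
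\end{proof}

Theorem~\ref{main} is the case $V=0$, $q=p$.

\section{Examples}

\subsection{Complete intersections}

\begin{lemma}\label{vanish}
Let $X$ be a smooth projective surface in a smooth variety $Z$. Suppose that $T_Z$ is generated by global sections at the generic point of $X$, and that the normal bundle $N$ of $X$ has a filtration whose quotients are nef line bundles. Then $h_F(\Omega_X)=0$.
\end{lemma}

\begin{proof}
Pulling back the conormal sequence gives
$$0\to F^{e*}N^\vee\to F^{e*}(\Omega_Z|_X)\to F^{e*}\Omega_X\to0.$$
The vector fields on $Z$ define an injection of sheaves $\Omega_Z|_X\to\cO_X^m$. As $F$ is flat, $h^0(X;F^{e*}(\Omega_Z|_X))\leq m$ for all $e$. If $A$ is nef, then
$$h^1(X;\cO_X(-p^eA))=h^1(X;\cO_X(K_X+p^eA))=O(p^e)$$
by asymptotic Riemann--Roch \cite[VI.2.15]{Kol}. Thus $h^1(X;F^{e*}N^\vee)=O(p^e)$, and so $h^0(X;F^{e*}\Omega_X)=O(p^e)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{ci}]
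The restriction theorem of Mehta and Ramanathan \cite{MR} holds in every characteristic. It gives a smooth surface $X\subseteq Y$, cut out by general members of $|m_1H|,\dots,|m_{n-2}H|$ for suitable $m_i>0$, such that $E|_X$ is torsion free and semistable. (If $n=2$, take $X=Y$.) The normal bundle of $X$ in $Z$ is an extension of $N_{Y/Z}|_X$ by $N_{X/Y}$, and both are sums of nef line bundles. Since $X$ is general, it meets the open set where $T_Z$ is globally generated. By Lemma~\ref{vanish} and Theorem~\ref{main},
$$m_1\cdots m_{n-2}\,\Delta(E)\cdot H^{n-2}=\Delta(E|_X)\geq0.\qedhere$$
\end{proof}

\subsection{Higgs sheaves of negative discriminant}

\begin{proof}[Proof of Theorem~\ref{higgs}]
Conditions (iii) and (iv) are equivalent by Lemma~\ref{hF}, and they hold for the surfaces of Corollary~\ref{ci} by Lemma~\ref{vanish}. Theorem~\ref{general}, with $V=\Omega_X$ and $q\geq\rk E$, shows that (iv) implies (i). Clearly (i) implies (ii). It remains to show that (ii) fails if $F^{e*}\Omega_X$ contains an ample line bundle $A$.

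Put $Q=p^e$. The $Q^{\text{th}}$ power map identifies $R=\Sym F^{e*}T_X$ with a subalgebra of $\Sym T_X$, over which $\Sym T_X$ is locally free of rank $Q^2$. Let $P=\Sym T_X\otimes_R\cO_X$, a vector bundle of rank $Q^2$. For $\ell\geq1$, the nonzero map $F^{e*}T_X\to A^{-1}$ makes the truncated algebra $\bigoplus_{j=0}^{\ell-1}A^{-j}$ into an $R$-module. Consider the Higgs bundle
$$W=\Sym T_X\otimes_R\bigoplus_{j=0}^{\ell-1}A^{-j}.$$
It has a decreasing filtration with quotients $P\otimes A^{-j}$, for $0\leq j<\ell$. By (\ref{add}),
$$\delta(W)=\delta(P)-\frac{\ell^2-1}{12}A^2.$$

Choose a rational vector field $v$ such that $v^Q$ has nonzero image in $A^{-1}$. At the generic point, multiplication by $v^Q$ maps the $j^{\text{th}}$ quotient of the filtration isomorphically onto the next one, for $j<\ell-1$. So, if $S\subseteq W$ is a nonzero invariant subsheaf, the ranks $s_j$ of its graded pieces satisfy $s_0\leq\dots\leq s_{\ell-1}$. Writing $\mu_{\max}(P)$ and $\mu_{\min}(P)$ for the extreme Harder--Narasimhan slopes of the vector bundle $P$, we get
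$$\mu(S)\leq\mu_{\max}(P)-\frac{\sum_j js_j}{\sum_j s_j}\,A\cdot H\leq\mu_{\max}(P)-\frac{\ell-1}2A\cdot H.$$
For a nonzero torsion free Higgs quotient of $W$, the ranks of the graded pieces are nonincreasing. In the same way, its slope is at least $\mu_{\min}(P)-\frac{\ell-1}2A\cdot H$.

Therefore $\Var(W)\leq(\mu_{\max}(P)-\mu_{\min}(P))^2$, a bound independent of $\ell$. By (\ref{hodge}), some Harder--Narasimhan factor $W'$ of the Higgs bundle $W$ satisfies
$$\delta(W')\leq\delta(P)+\frac{(\mu_{\max}(P)-\mu_{\min}(P))^2}{H^2}-\frac{\ell^2-1}{12}A^2.$$
The right hand side tends to $-\infty$ with $\ell$.
\end{proof}

\subsection{Smooth fibrations}

Smooth non-isotrivial families over a projective curve exist in every characteristic, because the moduli space of curves of genus at least three contains complete curves \cite{Oort}. On these surfaces we use direct images under Frobenius, which were shown to violate Bogomolov's inequality on certain surfaces with $c_1^2>2c_2$ by H.~Sun \cite[Theorem 7.1]{Sun}.

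\begin{proof}[Proof of Theorem~\ref{sharp}]
Let $f\colon X\to B$ be the family, and put $\omega=K_{X/B}$. By a theorem of Szpiro \cite{Szp}, $\omega$ is nef and $\omega^2>0$. The exact sequence
$$0\to f^*\Omega_B\to\Omega_X\to\cO_X(\omega)\to0$$
gives $c_1^2(X)-2c_2(X)=\omega^2$. Its Frobenius pullbacks, together with asymptotic Riemann--Roch, give $h_F(\Omega_X)\leq\omega^2/2$.

Let $Q=p^e$ and $E=F^e_*\cO_X$. By Grothendieck--Riemann--Roch,
$$\ch(E)\td(X)=Q^2+Q\td_1(X)+\td_2(X)$$
modulo numerical equivalence. Divide by $Q^2$, take logarithms, and compare the terms of degree two. Since $\td_2-\td_1^2/2=(2c_2-c_1^2)/24$, the result is
$$\delta(E)=-(1-Q^{-2})\frac{\omega^2}{12}.$$

The restriction of $E$ to a fiber $X_b$ is $F^e_*\cO_{QX_b}$, an iterated extension of copies of $F^e_*\cO_{X_b}$. On a curve of genus at least two, direct image under Frobenius preserves semistability \cite{MP}. So $E$ is semistable on every closed fiber, and hence on the generic fiber.

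Extend a Jordan--H\"older filtration on the generic fiber to a filtration of $E$ with torsion free quotients $E_i$. Then $(\nu(E_i)-\nu(E))\cdot X_b=0$, so $(\nu(E_i)-\nu(E))^2\leq0$ by the Hodge index theorem. By (\ref{add}), some $E_i$ has $\delta(E_i)\leq\delta(E)$. This sheaf is stable on the generic fiber, and the $H$-slopes of its subsheaves are bounded above. It is therefore stable with respect to $H+aX_b$ for $a\gg0$. Applying Theorem~\ref{main} with this polarization, we find
$$(1-Q^{-2})\frac{\omega^2}{12}\leq-\delta(E_i)\leq\frac{h_F(\Omega_X)}6\leq\frac{\omega^2}{12}.$$
Letting $e\to\infty$ proves both assertions.
\end{proof}

\end{document}
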